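\documentclass[11pt]{amsart}
\usepackage{amssymb, enumerate}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Mer}{\mathcal{M}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Vt}{\widetilde{V}}
\newcommand{\hc}{\hat h_{\mathrm{crit}}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Hyperbolicity of Dynatomic Varieties]{Hyperbolicity of Dynatomic Varieties and Uniform Bounds on Meromorphic Preperiodic Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{37P35, 32Q45 (primary); 37P45, 30D35 (secondary)}

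\begin{abstract}
Let $Y$ be a connected Riemann surface with a proper holomorphic map of degree at most $D$ to $\CC$, and let $f$ be a non-isotrivial rational map of degree $d\ge2$ whose coefficients are meromorphic on $Y$. We bound the number of preperiodic points of $f$ that are meromorphic on $Y$ in terms of $d$ and $D$ alone. This is the Morton--Silverman conjecture for $\PP^1$ in the setting of value distribution theory. We also show that every projective model of a family of rational maps with a sufficiently long marked finite orbit is Kobayashi hyperbolic modulo a proper algebraic subset, and that such families over a punctured disc have no essential singularities.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Bounding the Number of Preperiodic Points}

Write $\Mer(Y)$ for the field of meromorphic functions on a connected Riemann surface $Y$. In Vojta's dictionary $\Mer(\CC)$ plays the role of $\QQ$, and a number field of degree $D$ corresponds to $\Mer(Y)$ for a $D$-sheeted branched cover $Y\to\CC$. For torsion on abelian varieties, the basic uniformity result on the analytic side is due to Nadel \cite{Nad}.

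\begin{thm}[Nadel]
For each $g\ge1$ there is an integer $n(g)$ such that a principally polarized abelian variety of dimension $g$ over $\Mer(\CC)$ with a full level-$n$ structure, $n\ge n(g)$, is constant.
\end{thm}

In dynamics, torsion points are replaced by preperiodic points, that is, points with finite forward orbit. Morton and Silverman \cite{MS} conjectured that a rational map of degree $d\ge 2$ over a number field $K$ has a number of $K$-rational preperiodic points bounded in terms of $d$ and $[K:\QQ]$. We prove the analytic form of this statement. Call a rational map over $\Mer(Y)$ \emph{isotrivial} if it is conjugate, over an algebraic closure, to a map with constant coefficients.

\begin{thm}\label{main}
Fix integers $d\ge2$ and $D\ge1$. There is an integer $N_0=N_0(d,D)$ with the following property. Let $Y$ be a connected Riemann surface with a proper holomorphic map $Y\to\CC$ of degree at most $D$, and let $f\in\Mer(Y)(z)$ be non-isotrivial of degree $d$. Then every finite forward orbit of $f$ in $\PP^1(\Mer(Y))$ has fewer than $N_0$ elements. In particular,
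\[
\#\{x\in\PP^1(\Mer(Y)): x\text{ is preperiodic for }f\}\le N_0^2\,d^{N_0}.
\]
\end{thm}

No growth condition is imposed. The cover may have infinitely many branch points, the map may degenerate at infinitely many points of $Y$, and the preperiodic points may collide infinitely often. There is also a local statement, in the style of the big Picard theorem. Let $\Delta$ be the unit disc and $\Delta^*=\Delta\smallsetminus\{0\}$.

\begin{thm}\label{picard}
Suppose that $f\in\Mer(\Delta^*)(z)$ has degree $d\ge 2$ and has a finite forward orbit in $\PP^1(\Mer(\Delta^*))$ with at least $N_0(d,1)$ elements. Then $f$ is conjugate over $\Mer(\Delta^*)$ to a map with coefficients in $\Mer(\Delta)$.
\end{thm}

Earlier work concerns function fields of algebraic curves, which are the special case of Theorem~\ref{main} in which $Y$ and all the functions are algebraic; there $D$ is a bound for the gonality. Doyle and Poonen \cite{DP} treated the family $z^d+c$, and Doyle and Faber \cite{DF} some further one-parameter families. The closest result is that of Ji and Xie \cite{JX}, who treated every one-parameter family, with a bound depending on the family. Looper \cite{Loo} treated all polynomials assuming a higher-dimensional form of the $abc$ conjecture. For abelian varieties over function fields see Looper--Yap \cite{LY} and Gao--Gu \cite{GG}.

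For a one-parameter family, the meromorphic statement follows from the growth of gonality proved in \cite{JX} (see Lemma~\ref{bloch} below). With more parameters, a transcendental curve can be Zariski dense in a variety of large dimension, and information about algebraic curves is not known to rule this out. We prove nothing here about number fields, where R.~Zhang \cite{Zha} recently treated $z^d+c$ for $d\ge4$, or about $\PP^n$ with $n\ge2$.

\subsection{Notation, Dynatomic Varieties, and the Proof Strategy}

Fix $d\ge2$. Rational maps of degree $d$ form the complement of the resultant hypersurface in $\PP^{2d+1}$. If a point has at least three elements in its forward orbit, there is a unique coordinate in which the orbit begins $0\mapsto1\mapsto\infty$. Thus maps with such a marked point are parametrized by
\[
X_d=\{f:\ \deg f=d,\ f(0)=1,\ f(1)=\infty\}\subset\PP^{2d+1}.
\]

\begin{define}
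A \textbf{dynatomic variety of level $N$} is an irreducible closed subvariety $V\subset X_d$ of positive dimension such that, for the generic member $f$ of $V$, the forward orbit of $0$ has exactly $N$ elements.
\end{define}

We do not ask that $V$ be maximal with this property, so all subfamilies are included. Recall that a projective variety $W$ is \emph{Kobayashi hyperbolic modulo} $Z\subset W$ if the Kobayashi pseudodistance between two distinct points is positive unless both lie in $Z$.

\begin{thm}\label{kob}
Let $V$ be a dynatomic variety of level $N\ge N_0(d,1)$. Every projective variety birational to $V$ is Kobayashi hyperbolic modulo a proper Zariski closed subset.
\end{thm}

For full level structures, the corresponding refinements of Nadel's theorem are due to Rousseau \cite{Rou}, Brunebarbe \cite{Bru}, and Deng \cite{Deng}. There, high level forces high ramification along the boundary. Dynatomic covers need not have such ramification, and we use expansion of the dynamics instead.

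Our strategy is as follows. Each $k$-element subset $I$ of the orbit gives a rational map from $V$ to the moduli space $\Mb_{0,k}$ of stable pointed curves of genus zero. The Weil--Petersson metric on $M_{0,k}$ represents the class $\kappa$ and has holomorphic sectional curvature at most $-c/k$. Following Nadel, we multiply its pullback by the norm of a section that cancels the poles. The curvature stays negative if $\kappa/k$ is large compared with the divisor on which $I$ degenerates. We verify this on average over $I$. At a place of bad reduction, the points where $f^n$ expands strongly lie in $2d^n$ small discs, so a set of $k\gg d^n$ points forms tight clusters. This makes $\kappa/k$ at least about $n$ times the critical height, while the degeneration divisor stays bounded once $N$ is large compared with $k$.

Several ingredients have a history. Liu \cite{Liu} used Weil--Petersson curvature to prove height inequalities. The energy estimates in \S\ref{local} are versions of those of Baker \cite{Bak} and Favre--Rivera-Letelier \cite{FRL}. The idea that a typical tuple of preperiodic points rarely collides at good places comes from Looper \cite{Loo}.

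In \S\ref{local} we prove the estimates at one place, and in \S\ref{global} we add them up to obtain a big divisor. We construct the negatively curved metric in \S\ref{curv} and deduce the theorems in \S\ref{proofs}.

\section{Expansion and clustering}\label{local}

Let $\KK$ be an algebraically closed field, complete for a nontrivial non-archimedean absolute value, with residue characteristic zero. Let $f\in\KK(z)$ have degree $d$, and choose a homogeneous lift $F$ whose largest coefficient has absolute value $1$. For $x,y\in\PP^1(\KK)$, with lifts $\mathbf x,\mathbf y\in\KK^2$ of maximum norm $1$, put
\[
r=-\log|\Res F|,\qquad \lambda(x,y)=-\log|\mathbf x\wedge \mathbf y|,\qquad u(x)=-\log\|F(\mathbf x)\|.
\]
Thus $e^{-\lambda}$ is the chordal ultrametric; write $f^\#$ for the derivative of $f$ in this metric. We have $0\le u\le r$ and $|F(\mathbf x)\wedge F(\mathbf y)|\le|\mathbf x\wedge\mathbf y|$, so
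\begin{equation}\label{lip}
\lambda(f(x),f(y))\ge\lambda(x,y)-2r,\qquad \log f^\#\le 2r.
\end{equation}
Define
\[
G(x)=-\sum_{j\ge0}\frac{u(f^j(x))}{d^{j+1}},\qquad
g(x,y)=\lambda(x,y)+G(x)+G(y)+\frac{r}{d(d-1)}.
\]
Then $-r\le G\le0$ and $-2r\le g-\lambda\le r$.

We use the following facts from \cite[Chapters 8 and 10]{BR}. The functions $\lambda$, $G$, $g$ extend to the Berkovich line, which carries an $f$-invariant probability measure $\mu$. The potential $U(x)=\int\lambda(x,y)\,d\mu(y)$ is continuous, $U+G$ is constant, and
\begin{equation}\label{green}
g(x,y)=\lambda(x,y)-U(x)-U(y)+\int U\,d\mu .
\end{equation}
In particular $\int g(x,y)\,d\mu(x)=0$. Sums over $c$ will run over the $2d-2$ critical points of $f$, with multiplicity. The constant in the following known identity is the Lyapunov exponent (compare \cite{Oku}).

\begin{lem}\label{lyap}
There is a real number $L\le2r$ such that every non-critical $x\in\PP^1(\KK)$ satisfies
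\[
\log f^\#(x)=L-\sum_c g(x,c)+2G(f(x))-2G(x).
\]
\end{lem}

\begin{proof}
Since $|d|=1$, we have $f^\#(x)=|\det DF(\mathbf x)|/\|F(\mathbf x)\|^2$. Factoring the Jacobian shows that $\log f^\#(x)+\sum_c\lambda(x,c)-2u(x)$ is constant. Substituting $u=G\circ f-dG$ gives the identity for some $L$. Its right side is at most $2r$ by \eqref{lip}, hence at most $2r$ on the Berkovich line by continuity. Integrating against $\mu$ gives $L\le2r$.
\end{proof}

\begin{lem}\label{hilb}
Suppose $r>0$. Let $m\ge1$ be an integer, put $\tau=2mr$, and define $g_\tau$ by replacing $\lambda$ with $\lambda_\tau=\min(\lambda,\tau)$ in the definition of $g$. There is a map $\Phi$ from $\PP^1(\KK)$ to a real Hilbert space such that
\[
|\langle\Phi(x),\Phi(y)\rangle-g_\tau(x,y)|\le 2d^{-m}r\qquad\text{for all }x,y.
\]
\end{lem}

\begin{proof}
For signed measures on the Berkovich line,
\[
\langle\nu,\nu'\rangle:=\iint\lambda_\tau\,d\nu\,d\nu'=\int_0^\tau\sum_B\nu(B)\nu'(B)\,dt,
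\]
where $B$ runs over the open discs of radius $e^{-t}$. This form is positive semidefinite. Put $\Phi(x)=\delta_x-\mu$ and $U_\tau(x)=\int\lambda_\tau(x,y)\,d\mu(y)$. By \eqref{green}, it suffices to prove $0\le U-U_\tau\le d^{-m}r$ on the Berkovich line.

Suppose $x,y\in\PP^1(\KK)$ and $\lambda(x,y)\ge\tau$. For $j<m$, \eqref{lip} gives $\lambda(f^j(x),f^j(y))\ge2r>r$. Since $F$ is $1$-Lipschitz on vectors of norm $1$ and $u\le r$, it follows that $u(f^j(x))=u(f^j(y))$. Hence $|G(x)-G(y)|\le d^{-m}r$. By continuity, $U$ varies by at most $d^{-m}r$ on each closed Berkovich disc of radius $e^{-\tau}$. If $\xi$ lies in such a disc, then $U_\tau(\xi)$ is the value of $U$ at the boundary point of the disc; otherwise $U_\tau(\xi)=U(\xi)$. Finally $U_\tau\le U$ because $\lambda_\tau\le\lambda$.
\end{proof}

Now let $P\subset\PP^1(\KK)$ be a finite forward orbit with $N\ge3$ elements, and put
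\begin{equation}\label{beta}
m=\lceil\log_dN\rceil,\qquad \eta=\frac{2m+3}{N},\qquad
\beta=\eta r+\frac1{N^2}\sum_{\substack{x,y\in P\\x\ne y}}g(x,y).
\end{equation}
For $n\ge1$ write $\Lambda_n(x)=\log^+(f^n)^\#(x)$, so that $0\le\Lambda_n\le2nr$. The symbol $\avg$ denotes the average over a finite set.

\begin{prop}\label{expand}
We have $\beta\ge0$. If $m\ge2dn$ and $N\ge 2dn(8nm+2)$, then
\[
\avg_{x\in P}\Lambda_n(x)\ge nL-3r-4dn\sqrt{mr\beta}.
\]
\end{prop}

\begin{proof}
If $r=0$, then $g=\lambda\ge0$ and $L\le0$, so both claims hold. Suppose $r>0$ and apply Lemma~\ref{hilb}, whose error term is at most $2r/N$. We have $g_\tau\le g$ and $g_\tau(x,x)\le(2m+1)r$. Thus $\|\Phi(x)\|^2\le4mr$ for all $x$, and $\bar\Phi=\avg_{x\in P}\Phi(x)$ satisfies $\|\bar\Phi\|^2\le\beta$. This proves the first claim.

We next check that every $x$ satisfies
\begin{equation}\label{trunc}
\Lambda_n(x)\ge nL-2r-\sum_{j<n}\sum_c g_\tau(f^j(x),c).
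\end{equation}
If $\lambda(f^j(x),c)\le\tau$ for all $j<n$ and all $c$, this follows from Lemma~\ref{lyap} and the chain rule. Otherwise one of the terms has $\lambda_\tau=\tau$. Since $g_\tau\ge\lambda_\tau-2r$ and $L\le 2r$, the right side of \eqref{trunc} is then at most $2nr+2n(2d-2)r-2mr\le0$.

Because $P$ is a forward orbit, $\sum_{x\in P}\Phi(f^j(x))-\sum_{x\in P}\Phi(x)$ telescopes to $2j$ terms. For $j<n$ the Cauchy--Schwarz inequality therefore gives
\[
\avg_{x\in P}g_\tau(f^j(x),c)\le\sqrt{4mr}\Bigl(\sqrt\beta+\frac{2n}N\sqrt{4mr}\Bigr)+\frac{2r}N
=2\sqrt{mr\beta}+\frac{(8nm+2)r}{N}.
\]
Now average \eqref{trunc} over $P$; the double sum has fewer than $2dn$ terms.
\end{proof}

Let $I\subset\PP^1(\KK)$ have $k\ge4$ elements, and put
\[
w(j)=\frac{(j-1)(k-j-1)}{k-1}=(j-1)-\frac{j(j-1)}{k-1}.
\]
The convex hull of $I$ in the Berkovich line is a metric tree. Give weight $w(j)=w(k-j)$ to a bounded edge that separates $I$ into sets of sizes $j$ and $k-j$, and let $\kappa(I)$ be the weighted sum of the lengths of the bounded edges.

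\begin{prop}\label{cluster}
For every $n\ge1$,
\[
\kappa(I)\ge\sum_{x\in I}\Lambda_n(x)-4nd^nr-\frac1{k-1}\sum_{\substack{x,y\in I\\x\ne y}}\lambda(x,y).
\]
\end{prop}

\begin{proof}
First we claim that if $\Lambda_n(x)>0$, then some zero or pole $a$ of $f^n$ has $\lambda(x,a)\ge\Lambda_n(x)$. After replacing $z$ by $1/z$ in the source, assume $|x|\le1$. Write $f^n=A/B$ with coprime polynomials; we may assume $A(x)B(x)\ne0$. Then
\[
(f^n)^\#(x)=\frac{|A'B-AB'|}{\max(|A|,|B|)^2}(x)\le\max\Bigl(\Bigl|\frac{A'}A(x)\Bigr|,\Bigl|\frac{B'}B(x)\Bigr|\Bigr)\le\max_{AB(a)=0}\frac1{|x-a|},
\]
which proves the claim.

For $t>0$, partition $I$ by the equivalence relation $\lambda(x,y)\ge t$, and let $b(t)$ be the number of classes. For almost all $t$, the points of the tree at distance $t$ from the Gauss point correspond to the classes $C\ne I$. Since $w(1)=w(k-1)=0$ and $w(k)<0$,
\[
\kappa(I)\ge\int_0^\infty\sum_Cw(\#C)\,dt=\int_0^\infty(k-b(t))\,dt-\frac1{k-1}\sum_{x\ne y}\lambda(x,y).
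\]
By the claim, the points with $\Lambda_n(x)\ge t$ occupy at most $2d^n$ classes. Hence
\[
k-b(t)\ge\#\{x\in I:\Lambda_n(x)\ge t\}-2d^n.
\]
Use this for $t\le2nr$, and use $k-b(t)\ge0$ for larger $t$.
\end{proof}

\section{Heights and bigness}\label{global}

Let $T$ be a smooth projective complex curve, $K=\CC(T)$, and $f\in K(z)$ a map of degree $d$ whose critical points are $K$-rational. Each $v\in T$ gives an absolute value $e^{-\ord_v}$, and we attach a subscript $v$ to the quantities of \S\ref{local}. Let $h(x)$ and $h(f)$ be the degrees of $x\colon T\to\PP^1$ and $f\colon T\to\PP^{2d+1}$, and put
\[
\hat h(x)=\lim_{j\to\infty} d^{-j}h(f^j(x)),\qquad \hc(f)=\sum_c\hat h(c),\qquad \rho=\sum_vr_v=2d\,h(f).
\]
The product formula gives $\sum_v\lambda_v(x,y)=h(x)+h(y)$ for $x\ne y$, and $\sum_vu_v(x)=dh(x)+h(f)-h(f(x))$. Hence $\sum_vG_v(x)=\hat h(x)-h(x)-h(f)/(d-1)$. It also gives $\sum_v\log f^\#_v(x)=2h(x)-2h(f(x))$ for non-critical $x$. Summing the definition of $g$ and the identity of Lemma~\ref{lyap}, we obtain
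\begin{equation}\label{sums}
\sum_vg_v(x,y)=\hat h(x)+\hat h(y),\qquad \sum_vL_v=\hc(f).
\end{equation}
So if $P\subset\PP^1(K)$ is a finite forward orbit and $x\ne y$ lie in $P$, then
\begin{equation}\label{small}
\sum_v\beta_v=\eta\rho,\qquad \sum_v\lambda_v(x,y)\le2\rho .
\end{equation}

Up to conjugacy, the Latt\`es maps of degree $d$ consist of finitely many rigid maps and finitely many flexible one-parameter families \cite{Mil}. They will be treated separately.

\begin{lem}\label{crit}
There is a constant $c_1=c_1(d)>0$ with the following property. If $f\in X_d(K)$, the point $0$ is preperiodic, and the general fiber of $f$ is not Latt\`es, then $\hc(f)\ge c_1\rho$.
\end{lem}

\begin{proof}
First consider a non-Latt\`es $f\in X_d(\Qb)$ with $0$ preperiodic, and use absolute Weil heights. Here $C$ denotes various constants depending only on $d$. Ingram \cite[Theorem~1]{Ing} proved that an ample height $h_M$ on the moduli space satisfies $h_M(f)\le C\hc(f)+C$. By \cite[p.~103]{Sil}, some conjugate $f_1$ of $f$ has $h(f_1)\le Ch_M(f)+C$. The preperiodic points of $f_1$ have height at most $Ch(f_1)+C$, and $f$ is obtained from $f_1$ by moving three of them to $0,1,\infty$. Therefore $h(f)\le C\hc(f)+C$.

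Now let $f$ be as in the statement. If $T$ and $f$ are defined over $\Qb$, apply the last inequality to the fibers $f_t$, divide by a height of $t\in T(\Qb)$ of degree one, and let that height tend to infinity. By \cite[Theorem~4.1]{CS}, the canonical height of the specialization of $c$, divided by the height of $t$, tends to $\hat h(c)$. So $h(f)\le C\hc(f)$ over $K$.

In general, spread out $T$, $f$, and the critical points over a $\Qb$-variety and specialize at a general $\Qb$-point. This preserves the hypotheses and $h(f)$. It increases none of the degrees $h(f^j(c))$, so it does not increase $\hc(f)$. The inequality follows.
\end{proof}

Let $V$ be a dynatomic variety of level $N$ whose general member is not Latt\`es, and let $2d+2\le k\le N$. Write $P\subset\PP^1(\CC(V))$ for the orbit of $0$, and $I_0$ for the set of its first $2d+2$ elements. The letter $I$ will run over the $k$-element subsets of $P$, each ordered along the orbit. Choose a smooth projective model $\Vt$ of $V$ on which the following are all morphisms: the map to $\PP^{2d+1}$, each $x\in P$, and the moduli maps
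\[
\psi_I\colon\Vt\to\Mb_{0,k},\qquad \psi_0\colon\Vt\to\Mb_{0,2d+2}
\]
of the configurations $I$ and $I_0$. A map of degree $d$ is determined by its values at $2d+1$ points, so $\psi_0$ is generically injective. Fix a dense Zariski open set $V^\circ\subset\Vt$ that maps isomorphically onto an open subset of $V$, contains no Latt\`es map, and on which the $N$ points are distinct and $\psi_0$ is an immersion.

The class $\kappa=\kappa_1$ on $\Mb_{0,k}$ is the sum of the canonical class and the boundary. It is represented by $\sum_{2\le j\le k/2}w(j)\delta_j$, where $\delta_j$ is the reduced divisor of curves with a node separating $j$ marked points from the rest \cite{AC,Pan}. Let $H$ be the pullback to $\Vt$ of a hyperplane in $\PP^{2d+1}$. Let $\partial_I$ be the reduced divisor of points that $\psi_I$ or $\psi_0$ sends to the boundary, and put
\[
\bar\kappa=\avg_I\psi_I^*\kappa,\qquad \mathcal D=\avg_I\partial_I .
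\]

\begin{prop}\label{big}
For each $A>0$ there are integers $k\ge2d+2$ and $N_1\ge k$, depending only on $d$ and $A$, such that
\[
\tfrac1k\bar\kappa-A(\mathcal D+H)
\]
is big whenever $N\ge N_1$.
\end{prop}

\begin{proof}
Put $c_2=(2d+2)(2d+1)+3$. Choose $n$ with $c_1n\ge7+Ac_2$, and set $k=4nd^n$. Since $m\to\infty$ and $m\eta\to0$ as $N\to\infty$, we can choose $N_1\ge k$ so that for $N\ge N_1$ the hypotheses of Proposition~\ref{expand} hold, and also $4dn\sqrt{m\eta}\le1$ and $k^2\eta\le1$.

We first bound $\mathcal D$. Let $R$ be the divisor of the resultant on $\Vt$, and let $E_{xy}$ be the pullback of the diagonal of $\PP^1\times\PP^1$ under $(x,y)$. For $x\in P$, take local nowhere vanishing lifts $F$, $\mathbf x$, $\mathbf x'$ of the morphisms $f$, $x$, $f(x)$. Then $F(\mathbf x)=a\mathbf x'$ for a regular function $a$, and these functions define a divisor $E_x$. The orders of $R$, $E_{xy}$, $E_x$ along a prime divisor, or at a point of a curve meeting $V^\circ$, are the quantities $r$, $\lambda(x,y)$, $u(x)$ of the corresponding valuation.

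Since $P$ is finite, \eqref{beta} expresses $\beta$ as a fixed $\QQ$-linear combination of these quantities. Let $\mathcal B$ be the same combination of the divisors. It is effective, by Proposition~\ref{expand} applied at each prime divisor. Let $E_0$ be the sum of the $E_{xy}$ over unordered pairs in $I_0$. We claim that
\begin{equation}\label{bdry}
\mathcal D\le R+k^2\mathcal B+E_0 .
\end{equation}
This is clear along a component of $R$, because the coefficients of $\mathcal D$ are at most $1$. Away from $R$ we have $\mathcal B=N^{-2}\sum_{x\ne y}E_{xy}$. A configuration degenerates only where two of its points meet, so $\partial_I\le E_0+\frac12\sum_{x\ne y\in I}E_{xy}$. Averaging over $I$ proves \eqref{bdry}.

Now let $T\to\Vt$ be a curve meeting $V^\circ$. Replacing $T$ by a finite cover, assume that the critical points are rational over $\CC(T)$. The local intersection numbers of $T$ with the boundary divisors of $\Mb_{0,k}$ are the edge lengths of the tree spanned by $I$, so $\psi_I^*\kappa\cdot T=\sum_v\kappa_v(I)$. By \eqref{small} and the Cauchy--Schwarz inequality, $\sum_v\sqrt{r_v\beta_v}\le\sqrt\eta\,\rho$. Thus Proposition~\ref{expand} and \eqref{sums} give
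\[
\avg_{x\in P}\sum_v\Lambda_{n,v}(x)\ge n\hc(f)-4\rho .
\]
Sum Proposition~\ref{cluster} over $v$ and average over $I$. With \eqref{small} and Lemma~\ref{crit}, this yields
\[
\tfrac1k\bar\kappa\cdot T\ge(n\hc(f)-4\rho)-\rho-2\rho\ge Ac_2\rho .
\]
On the other hand,
\[
R\cdot T=\rho,\quad \mathcal B\cdot T=\eta\rho,\quad E_0\cdot T\le(2d+2)(2d+1)\rho,\quad 2H\cdot T\le\rho .
\]
So $\frac1k\bar\kappa-A(R+k^2\mathcal B+E_0+2H)$ has nonnegative degree on every curve meeting $V^\circ$. A divisor that is nonnegative on all movable curves is pseudoeffective \cite{BDPP}. By \eqref{bdry}, the divisor in the statement is therefore a pseudoeffective divisor plus $AH$, and $H$ is big.
\end{proof}

\section{A negatively curved metric}\label{curv}

We now turn Proposition~\ref{big} into a curvature estimate. Put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. For a pseudometric $\gamma=\gamma_0\,i\,dz\wedge d\bar z$ on a Riemann surface, write $dd^c\log\gamma$ for $dd^c\log\gamma_0$. We use the Ahlfors--Schwarz lemma in the following form \cite[\S3]{Dem}: if $\log\gamma_0$ is subharmonic on $|z-z_0|<t$ and $dd^c\log\gamma\ge\epsilon\gamma$ as currents, then
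\begin{equation}\label{AS}
\gamma_0(z_0)\le C/(\epsilon t^2)
\end{equation}
with $C$ absolute.

\begin{thm}[Wolpert]\label{wp}
For $k\ge4$, the line bundle $\kappa$ on $\Mb_{0,k}$ has a continuous Hermitian metric, smooth over $M_{0,k}$, whose curvature there is the K\"ahler form $\omega_k=\pi^{-2}\omega_{\mathrm{WP}}$. There is an absolute constant $c_0>0$ such that every holomorphic curve $\phi$ in $M_{0,k}$ satisfies
\[
dd^c\log\phi^*\omega_k\ge\frac{c_0}k\,\phi^*\omega_k\qquad\text{wherever }d\phi\ne0 .
\]
\end{thm}

For the first assertion see \cite{Wol85}, and \cite[\S1]{Fin} for pointed curves. The second follows from the curvature formula of \cite[\S4]{Wol86}, which holds for surfaces of finite area. Indeed, the holomorphic sectional curvature at a unit harmonic Beltrami differential $\nu$ is a negative absolute constant times $\int|\nu|^2\,Q(|\nu|^2)\,dA$, where $Q$ is a positive self-adjoint operator fixing the constants. This integral is at least the reciprocal of the area $2\pi(k-2)$. We take $c_0$ to be rational.

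Let $\omega_H$ denote the pullback to $\Vt$ of the Fubini--Study form.

\begin{prop}\label{metric}
Fix $D\ge1$. There is an integer $N_2(d,D)$ such that, if $V$ has level $N\ge N_2$ and its general member is not Latt\`es, then after shrinking $V^\circ$ there are $\epsilon>0$ and a continuous positive Finsler metric $\Gamma$ on $V^\circ$ with the following properties. Let $Y$ be a connected Riemann surface and $\phi\colon Y\to\Vt$ a nonconstant holomorphic map whose image meets $V^\circ$.
\begin{enumerate}[\textup(a\textup)]
\item The pullback $\phi^*\Gamma$ extends to a pseudometric $\gamma$ on $Y$ with subharmonic logarithm, and $dd^c\log\gamma\ge\epsilon\gamma+(2D-1)\phi^*\omega_H$.
\item Suppose that $\pi\colon Y\to\CC$ is proper of degree at most $D$, and that the induced map $Y\to\PP^{2d+1}$ is injective on a general fiber of $\pi$. Then $\CC$ carries a nonzero pseudometric $\gamma'$ with subharmonic logarithm and $dd^c\log\gamma'\ge\epsilon\gamma'$.
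\end{enumerate}
\end{prop}

\begin{proof}
Put $b=2D-1$. Apply Proposition~\ref{big} with $A=4b/c_0$, and put $N_2=N_1$ and $\epsilon=c_0/(4k)$. Then $\epsilon\bar\kappa-bH-\mathcal D$ is big. Hence for some $q\ge1$ there is a nonzero section $s$ of $q(\epsilon\bar\kappa-bH)$ with $\operatorname{div}s\ge q\mathcal D$. Measure $s$ using the metric of Theorem~\ref{wp} and the Fubini--Study metric, scale it so that $\|s\|\le1$, and remove its zeros from $V^\circ$. On tangent vectors to $V^\circ$, define the squared length
\[
\Gamma=\|s\|^{2/q}\prod_I\sigma_I^{1/\binom Nk},\qquad\text{where }\ \sigma_I=\psi_I^*\omega_k+\psi_0^*\omega_{2d+2}.
\]
It is positive because $\psi_0$ is an immersion on $V^\circ$.

(a) We first work outside a discrete subset of $Y$. Two metrics satisfy
\[
dd^c\log(\alpha+\alpha')\ge\frac{\alpha}{\alpha+\alpha'}\,dd^c\log\alpha+\frac{\alpha'}{\alpha+\alpha'}\,dd^c\log\alpha' .
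\]
Since $2d+2\le k$ and $\alpha^2+\alpha'^2\ge(\alpha+\alpha')^2/2$, Theorem~\ref{wp} gives $dd^c\log\phi^*\sigma_I\ge2\epsilon\,\phi^*\sigma_I$. This also holds if $\psi_I\circ\phi$ is constant. The factor $\|s\|^{2/q}$ contributes $-\epsilon\avg_I\phi^*\psi_I^*\omega_k+b\,\phi^*\omega_H$. Therefore
\[
dd^c\log\gamma\ge\epsilon\avg_I\phi^*\sigma_I+b\,\phi^*\omega_H\ge\epsilon\gamma+b\,\phi^*\omega_H,
\]
the last step by the inequality of arithmetic and geometric means.

Let $y$ be a point of the discrete set, with local coordinate $\zeta$. If $\phi(y)\notin\partial_I$, then $\phi^*\sigma_I$ is bounded near $y$. In any case $\phi^*\sigma_I=O(|\zeta|^{-2})$, by \eqref{AS} applied to discs in a punctured neighborhood of $y$. Let $\theta$ be the proportion of sets $I$ with $\phi(y)\in\partial_I$. Then $\phi^*\mathcal D$ has multiplicity at least $\theta$ at $y$, so $\|s\circ\phi\|^{2/q}=O(|\zeta|^{2\theta})$. Thus $\gamma$ is bounded near $y$. Its logarithm extends subharmonically, and the inequality holds on all of $Y$.

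(b) We correct the product of $\gamma$ over the sheets by a discriminant, as in the classical branch point estimate for algebroid functions. Let $\ell=\deg\pi$. Near a general point of $\CC$, let $\gamma_1,\dots,\gamma_\ell$ be the branches of $\gamma$, and let $\mathbf a_1,\dots,\mathbf a_\ell$ be holomorphic lifts to $\CC^{2d+2}\smallsetminus\{0\}$ of the branches of $Y\to\PP^{2d+1}$. With Euclidean norms, put
\[
\chi_{ij}=\frac{\|\mathbf a_i\wedge\mathbf a_j\|^2}{\|\mathbf a_i\|^2\|\mathbf a_j\|^2}\le1,\qquad
\gamma'=\Bigl(\prod_i\gamma_i\prod_{i\ne j}\chi_{ij}\Bigr)^{1/\ell}.
\]
This is single-valued, and nonzero by the injectivity hypothesis. Let $\omega^{(i)}$ be the $i$th branch of $\phi^*\omega_H$. Then $dd^c\log\chi_{ij}\ge-\omega^{(i)}-\omega^{(j)}$, so (a) gives
\[
dd^c\log\gamma'\ge\frac1\ell\sum_i\bigl(\epsilon\gamma_i+(b-2(\ell-1))\,\omega^{(i)}\bigr)\ge\epsilon\gamma'
\]
away from the branch points. Near a point of $Y$ where $\pi$ has the form $z-z_0=\zeta^e$, each of the $e$ corresponding $\gamma_i$ is $O(|\zeta|^{-2(e-1)})$ relative to $i\,dz\wedge d\bar z$. Each of the $e(e-1)$ corresponding $\chi_{ij}$ is $O(|\zeta|^2)$. So $\gamma'$ is locally bounded, and the inequality extends across the branch points.
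\end{proof}

\section{Hyperbolicity and uniform bounds}\label{proofs}

Before proving the theorems, we deal with Latt\`es families by classical arguments.

\begin{lem}\label{lattes}
A dynatomic variety $V$ of level $N$ whose general member is Latt\`es is a curve, and its gonality tends to infinity with $N$, uniformly in $V$.
\end{lem}

\begin{proof}
A given map has finitely many points whose orbit has at most $N$ elements. So the map from $V$ to the moduli space has finite fibers, and $V$ is a curve of flexible Latt\`es maps with nonconstant modulus. The generic member is induced by $z\mapsto az+z_0$ on an elliptic curve $E$, with $a\in\mathbb Z$ and $z_0\in E[2]$, through a double cover $E\to\PP^1$ branched over the four postcritical points \cite{Mil}. Over an extension of $\CC(V)$ of degree at most $8$ we can define $E$, with one ramification point as origin, together with a point $z\in E$ above $0$. This point is torsion, say of order $t$. The orbit of $0$ lies in the image of $\mathbb Zz+E[2]$, so $t\ge N/4$. As $j(E)$ is nonconstant, a cover of $V$ of degree at most $8$ dominates the modular curve $X_1(t)$. The gonality of $X_1(t)$ tends to infinity with $t$ \cite{Abr}, and the lemma follows.
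\end{proof}

\begin{lem}\label{bloch}
Let $Y$ be as in Theorem~\ref{main}, and let $C$ be a smooth projective curve of gonality greater than $2D$. Every holomorphic map $Y\to C$ is constant.
\end{lem}

\begin{proof}
Let $\ell\le D$ be the degree of $Y\to\CC$. A nonconstant map would give, by summing over fibers, a nonconstant entire curve in $\operatorname{Sym}^\ell C$, which embeds in $\operatorname{Pic}^\ell C$. By Bloch's theorem \cite[\S9]{Dem}, the Zariski closure of this curve is a translate $a_0+A$ of a nonzero abelian subvariety of the Jacobian. As in \cite{AH}, the divisors $(a_0+a)+(a_0-a)$, $a\in A$, form an infinite family of linearly equivalent effective divisors of degree $2\ell$. This contradicts the gonality hypothesis.
\end{proof}

Choose $N_0(d,D)\ge N_2(d,D)$ so large that the curves of Lemma~\ref{lattes} with $N\ge N_0$ have gonality greater than $2D$. In particular they have genus at least $2$.

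\begin{proof}[Proof of Theorem~\ref{kob}]
The Latt\`es case is clear, since a curve of geometric genus at least $2$ is hyperbolic. In the other case, apply Proposition~\ref{metric} with $D=1$. Let $W$ be a projective model of $V$, and let $Z\subsetneq W$ be a Zariski closed set whose complement is identified with an open subset of $V^\circ$. A holomorphic disc in $W$ not contained in $Z$ lifts to $\Vt$. By Proposition~\ref{metric}(a) and \eqref{AS}, applied after automorphisms of $\Delta$, the pullback of $\Gamma$ is at most a fixed multiple of the Poincar\'e metric.

Let $p\in W\smallsetminus Z$ and $p'\ne p$. Choose a closed coordinate ball about $p$ that misses $Z$ and $p'$. Any chain of discs from $p$ to $p'$ yields a path, made of images of geodesics, that leaves this ball. Its initial piece inside the ball has $\Gamma$-length bounded below by a positive constant. Hence so is the Poincar\'e length of the chain.
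\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose $f$ has a finite forward orbit in $\PP^1(\Mer(Y))$ with $N\ge N_0$ elements. After conjugation, the orbit begins $0\mapsto1\mapsto\infty$. The coefficients of $f$ then define a holomorphic map $\phi\colon Y\to\PP^{2d+1}$, which is nonconstant because $f$ is not isotrivial. The Zariski closure of its image meets $X_d$ in a dynatomic variety $V$ of level $N$, and $\phi$ lifts, with Zariski dense image, to any smooth projective model of $V$. By Lemmas~\ref{lattes} and~\ref{bloch}, the general member of $V$ is not Latt\`es.

The ratios of the coefficients of $f$ generate a subfield of $\Mer(Y)$ over $\Mer(\CC)$, which is the function field of an intermediate cover \cite[\S8]{For}. Replacing $Y$ by that cover, we may assume that $\phi$ is injective on a general fiber of $Y\to\CC$. Proposition~\ref{metric}(b) now gives a nonzero pseudometric $\gamma'$ on $\CC$ with $dd^c\log\gamma'\ge\epsilon\gamma'$. Letting $t\to\infty$ in \eqref{AS} gives $\gamma'=0$, a contradiction.

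Thus each preperiodic point in $\PP^1(\Mer(Y))$ solves one of the equations $f^i(x)=f^j(x)$ with $0\le i<j<N_0$. Each equation has at most $d^i+d^j$ solutions, which gives the stated count.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{picard}]
Normalize $f$ as in the previous proof. We must show that $\phi\colon\Delta^*\to\PP^{2d+1}$ extends across $0$, and we may assume that it is nonconstant. Let $V$ be the resulting dynatomic variety. In the Latt\`es case $V$ has genus at least $2$, and Picard's theorem applies.

Otherwise Proposition~\ref{metric}(a) gives a nonzero pseudometric $\gamma$ on $\Delta^*$ with $dd^c\log\gamma\ge\epsilon\gamma+\phi^*\omega_H$. By \eqref{AS}, $|z|^2\gamma_0(z)$ is bounded near $0$. So its logarithm extends to a subharmonic function on $\Delta$, whose Laplacian has finite mass near $0$. It follows that
\[
\int_{0<|z|<1/2}\phi^*\omega_H<\infty .
\]
The Nevanlinna characteristic of $\phi$ on $t<|z|<1/2$ is therefore $O(\log(1/t))$. Hence the ratios of the coordinates of $\phi$ are meromorphic at $0$.
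\end{proof}

\end{document}
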